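# Weakly correlated marginals and the zero-error capacity of random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that pairwise couplings of $m$ finite random variables are realized by measurements in a tracial von Neumann algebra as soon as their maximal correlations are polynomially small in $m$ and their densities satisfy two mild bounds. The number of outcomes plays no role. We deduce that, for almost every graph on $n$ vertices, commuting-operator entanglement raises the number of messages that can be sent without error from about $2\log_2 n$ to a power of $n$.

## 1. Introduction and background

*Motivation and main goal.* Two inputs of a noisy channel are adjacent in its confusability graph $G$ if they can produce the same output. One use of the channel transmits $\alpha(G)$ messages without error, where $\alpha$ is the independence number. Cubitt, Leung, Matthews and Winter [8] discovered that shared entanglement can increase this number. We write $\alpha^*(G)$ for the optimum with finite-dimensional entanglement, and $\alpha^{co}(G)\ge\alpha^*(G)$ for the optimum in the commuting-operator model recalled below.

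The known separations, such as those of [6, 8, 14], rely on graphs with a special algebraic structure. For a typical graph, the available information is contained in the next two statements, where $\vartheta$ is the Lovász number.

**Theorem 1.1 (Bollobás–Erdős [5], Juhász [13]).** *With probability tending to one, $G=G(n,1/2)$ satisfies $\alpha(G)=(2+o(1))\log_2n$ and $\vartheta(G)=\Theta(\sqrt n)$.*

**Theorem 1.2 (Beigi [4], Duan–Severini–Winter [10]).** *Every graph satisfies $\alpha(G)\le\alpha^*(G)\le\vartheta(G)$.*

Beigi's argument also applies to $\alpha^{co}$. A large Lovász number does not by itself produce a code; see [11, 18] for recent separations in this direction. To our knowledge it was unknown whether entanglement of any kind improves on the logarithmic order for a random graph. Our goal is to show that, in the commuting-operator model, the true order is polynomial.

*The commuting-operator model.* A *measurement* is a finite family of positive operators summing to $1$. A code with $m$ messages consists of a unit vector $\psi$ in a Hilbert space, a measurement $(A_{i,u})_u$ for each message $i$, and a measurement $(B_{y,j})_{j\le m}$ for each channel output $y$. Every $A_{i,u}$ commutes with every $B_{y,j}$. To send $i$, the sender measures and feeds the outcome $u$ to the channel. The code has *zero error* if
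$$\langle\psi,A_{i,u}B_{y,j}\psi\rangle=0$$
whenever $j\ne i$ and $u$ can produce $y$. We let $\alpha^{co}(G)$ be the largest $m$ for which every channel with confusability graph $G$ has such a code.

A *tracial von Neumann algebra* $(\mathcal A,\tau)$ is a von Neumann algebra with a faithful normal tracial state. Left and right multiplications on $L^2(\mathcal A,\tau)$ commute. With $\psi=1$, measurements $(E_u)$ and $(F_v)$ in $\mathcal A$ thus give the outcomes $(u,v)$ with probability $\tau(E_uF_v)$. This probability vanishes only if $E_uF_v=0$.

*Our main results.* The first one solves a marginal problem, with no restriction on the sizes of the alphabets.

**Theorem 1.3.** *There is an absolute constant $C$ with the following property. Let $m\ge2$ and $\beta\ge2$, and let $\mu_1,\dots,\mu_m$ be probability measures of full support on finite sets $\Omega_1,\dots,\Omega_m$. For $i\ne j$, let $h_{ij}$ be the density, with respect to $\mu_i\otimes\mu_j$, of a coupling of $\mu_i$ and $\mu_j$, with $h_{ji}(v,u)=h_{ij}(u,v)$. Assume:*

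1. *(boundedness) $h_{ij}\le\beta$;*
2. *(overlap) $\sum_y\mu_i(y)h_{ij}(y,u)h_{ik}(y,v)\ge1/\beta$ for all $j,k\ne i$ and all $u,v$;*
3. *(weak correlation) the operator $L^2(\mu_j)\to L^2(\mu_i)$ with kernel $h_{ij}-1$ has norm at most $\lambda:=\beta^{-C}m^{-120}$.*

*Then there are measurements $(E_{i,u})_{u\in\Omega_i}$ in a tracial von Neumann algebra such that*
$$\tau(E_{i,u}E_{j,v})=\mu_i(u)\mu_j(v)h_{ij}(u,v)\qquad(i\ne j).$$

The norm in assumption 3 is the maximal correlation of the coupling. It can be tiny even if $h_{ij}$ vanishes on half of the pairs, and such zeros are reproduced exactly. This leads to our second result.

**Theorem 1.4.** *There are absolute constants $c,\varepsilon>0$ such that the following hold with probability tending to one.*

(A) *The graph $G=G(n,1/2)$ satisfies $\alpha^{co}(G)\ge cn^{1/240}$.*

(B) *The graph $G=G(n,1-n^{-\varepsilon})$ satisfies $\alpha(G)\le1+2/\varepsilon$ and $\alpha^{co}(G)\ge n^{1/250}$.*

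We have not optimized the exponents. Nor do we know whether the algebra can be taken finite-dimensional, so the corresponding question for $\alpha^*$ remains open.

The trace in Theorem 1.3 is defined by an infinite sum over planar graphs. The closest earlier construction is the pseudo-calibration of Barak, Hopkins, Kelner, Kothari, Moitra and Potechin [3] for the planted clique problem, and we borrow their factorization along extreme minimum separators. Their functional is commutative, and positive only up to a limited degree. Planarity will give positivity in all degrees. The link between planar graphs and commuting-operator strategies is due to Mančinska and Roberson [15]. Chan and Martin [7] and Gromada [12] used it to show that Hadamard graphs of equal order are quantum isomorphic. Those results rest on exact algebraic identities, whereas our hypotheses are inequalities.

*Organization of the paper.* Section 2 derives Theorem 1.4 and other consequences of Theorem 1.3, and examines its hypotheses. Theorem 1.3 is proved in Section 3.

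## 2. Consequences and limitations

*Codes from a spectral gap.* We begin with a deterministic statement.

**Proposition 2.1.** *Suppose that any two vertices, distinct or not, have at least $\delta n$ common neighbours in the complement $\overline G$ of an $n$-vertex graph $G$, where $\delta>0$. Suppose also that the nontrivial eigenvalues of the simple random walk on $\overline G$ have modulus at most $\rho$. Then*
$$\alpha^{co}(G)\ge\big\lfloor(\delta^2/2)^{C/120}\rho^{-1/120}\big\rfloor .$$

*Proof.* Let $m$ be the right-hand side; we may assume $m\ge2$. Let $d_u$ be the degrees in $\overline G$ and $d$ their sum. Take $\Omega_i=V(G)$ and $\mu_i(u)=d_u/d$. Let $h_{ij}(u,v)$ equal $d/(d_ud_v)$ on the edges of $\overline G$, and $0$ elsewhere. Since $\delta n\le d_u\le n$, assumptions 1 and 2 hold with $\beta=2/\delta^2$. The norm in assumption 3 is at most $\rho$.

Theorem 1.3 gives measurements with $E_{i,u}E_{j,v}=0$ whenever $i\neq j$ and $u,v$ are equal or adjacent in $G$. The inputs that can produce a given output $y$ form a clique $K_y$. Hence the support projections of the operators $\sum_{u\in K_y}E_{j,u}$, $j\le m$, are mutually orthogonal. Complete them to a measurement by enlarging the first one. The sender uses $(E_{i,u})_u$ on the left and the receiver uses this measurement on the right. The resulting code has zero error. ∎

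*Proof of Theorem 1.4.* Let $\overline G=G(n,q)$ with $q\ge n^{-1/4}$. With probability tending to one, all degrees are at least $qn/2$, one may take $\delta=q^2/2$, and the second singular value of the adjacency matrix is $O(\sqrt n)$ [17, Section 4.4]. Thus $\rho=O(q^{-1}n^{-1/2})$. Proposition 2.1 gives both lower bounds if $\varepsilon$ is small enough.

When $q=n^{-\varepsilon}$, the expected number of independent $k$-sets of $G$ is at most $n^{k-\varepsilon k(k-1)/2}$. This tends to zero for fixed $k>1+2/\varepsilon$. ∎

Proposition 2.1 also gives the bound $cn^{1/240}$ for every large Paley graph. In another direction, Alon has conjectured that the Shannon capacity of $G(n,1/2)$ is $O(\log n)$; see [2]. By Theorem 1.4, no upper bound that remains valid with commuting-operator entanglement can prove this.

*No-signalling boxes.* A bipartite no-signalling box is a family of couplings between Alice's marginals and Bob's marginals. Set $h_{ij}=1$ when $i,j$ are inputs of the same party. Theorem 1.3 then says that every box satisfying its three assumptions is a commuting-operator correlation.

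For instance, let $\ell\equiv1\pmod 4$ be a large prime, and let $(c_{xy})$ be any $m\times m$ matrix over $\mathbb F_\ell$. On questions $x,y$, the players must return $a,b$ such that $a+b+c_{xy}$ is a nonzero square. The uniform distributions on winning answers satisfy assumptions 1 and 2 with $\beta=3$, and their maximal correlation is $(\sqrt\ell+1)/(\ell-1)$. So the game has a perfect commuting-operator strategy if $m\le c\,\ell^{1/240}$. For uniform questions and a random matrix, Hoeffding's inequality and a union bound show that the classical value is at most $1/2+2\sqrt{(\log\ell)/m}$ with high probability.

*A counterexample.* Assumption 2 cannot be dropped. Let $\Omega_1=\Omega_2=\{0,1,-1\}$ have masses $1-2\eta,\eta,\eta$, and let $\Omega_3=\{\pm1\}$ be uniform. Put $h_{12}=1$ and $h_{13}(u,y)=h_{23}(u,y)=1+uy$. The maximal correlations are at most $\sqrt{2\eta}$. However, the conclusion would give
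$$E_{1,1}E_{2,-1}=\sum_yE_{1,1}E_{3,y}E_{2,-1}=0,$$
contrary to $h_{12}=1$.

*Another counterexample.* Polynomial decay in $m$ is necessary in assumption 3. Take uniform signs and $h_{ij}(u,v)=1-\eta uv$. The contractions $Y_i=E_{i,1}-E_{i,-1}$ would satisfy $0\le\tau((\sum_iY_i)^2)\le m-m(m-1)\eta$. This forces $\eta\le1/(m-1)$.

## 3. Proof of Theorem 1.3

We construct projections whose sum over each alphabet is exactly a large constant $L$, and then divide by $L$. These exact linear relations cause two difficulties. They make the Gram matrices singular, so that we cannot simply perturb the identity. They can also make the series defining the trace diverge. We treat the first point in Section 3.1 and postpone the second to Section 3.3.

### 3.1. General strategy

*Notation.* Put $L=(12C_0^3\beta^6)^{250}$, where $C_0\ge1$ is an absolute constant specified in Section 3.3. Since $\beta\ge2$, we can choose $C$ so that
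$$\lambda\le(mL^2)^{-120}.\tag{1}$$

Split each point of each $\Omega_i$ into $R$ copies of equal mass, where $R\ge\max(8\beta,2/\lambda)$. It suffices to treat the new spaces, since operators can be summed over copies. Let $\Omega$ be their disjoint union. We call its points *labels* and the sets $\Omega_i$ *classes*. Write $\mu=\sum_i\mu_i$ and $t=L\mu$.

Define a symmetric kernel $\gamma$ on $\Omega$ as follows. Between different classes, $\gamma=h_{ij}-1$. For two copies $u,v$ of the same point,
$$\gamma(u,v)=-\frac{1-1/L}{1-1/R}\Big(\delta_{uv}-\frac1R\Big).$$
In all other cases $\gamma=0$. Then $|\gamma|\le\beta$, each function $\gamma(u,\cdot)$ has mean zero on every class, and each block $L^2(\mu_j)\to L^2(\mu_i)$ of $\gamma$ has norm at most $\lambda$. Moreover,
$$\chi_i(u,v):=\sum_{y\in\Omega_i}\mu(y)\gamma(y,u)\gamma(y,v)\quad\text{satisfies}\quad|\chi_i|\le\beta^2,\quad1+\chi_i\ge1/\beta.\tag{2}$$
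The last inequality is assumption 2 if $u,v\notin\Omega_i$. Otherwise it follows from $|\chi_i|\le4\beta/R\le1/2$.

For $z\in\mathbb C$, set
$$g_z(u,v)=\gamma(u,v)-\frac zL\mathbf 1\{u,v\text{ are in the same class}\},\qquad h=1+g_1.$$
Then $0\le h\le\beta$, $h(u,u)=0$, and $h=h_{ij}$ between different classes.

*Diagrams.* A $(p,q)$-*diagram* $D$ is a finite simple graph, with vertex set $V$, together with lists of vertices $a=(a_1,\dots,a_p)$ and $b=(b_1,\dots,b_q)$. Repetitions are allowed. The listed vertices are the *roots*, and $A,B$ denote the sets underlying the two lists. We impose two conditions.

- *Planarity.* The graph can be drawn in a rectangle without crossings, together with *legs* joining $a_1,\dots,a_p$ to the left side and $b_1,\dots,b_q$ to the right side, in order from top to bottom.
- *Anchoring.* Every nonempty set of nonroots has at least three neighbours outside itself.

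Diagrams are taken up to isomorphism preserving the lists, and $\mathcal D(p,q)$ is the set of all of them. A diagram with at most two roots has no other vertex. In particular, $\mathcal D(0,0)$ consists of the empty diagram.

We use the bilinear pairing $\langle\cdot,\cdot\rangle$ on $L^2(\Omega^p,t^{\otimes p})$, and denote the corresponding transpose by $\mathsf T$. A diagram defines an operator $Z_D=Z_D(z)$ by
$$\langle\xi,Z_D\eta\rangle=\sum_{\sigma:V\to\Omega}\xi(\sigma a)\,\eta(\sigma b)\prod_{v\in V}t(\sigma v)\prod_{vw\text{ edge}}g_z(\sigma v,\sigma w).\tag{3}$$

A *separator* is a set of vertices meeting every path from $A$ to $B$, including paths of length zero. We need three special families.

- The *left diagrams* $\mathcal L(p,k)\subset\mathcal D(p,k)$ are those in which the $b_j$ are distinct and pairwise nonadjacent, $B$ is the only separator of size at most $k$, and every vertex outside $B$ is reachable from $A\setminus B$ in $D-B$.
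- The *middle diagrams* $\mathcal M(k)\subset\mathcal D(k,k)$ are those with $k$ disjoint paths from $A$ to $B$. By planarity, these paths join $a_j$ to $b_j$.
- For a nonempty interval $J\subset\{1,\dots,k\}$, let $J^+$ consist of $J$ and its adjacent indices in $\{1,\dots,k\}$. A *$J$-block* is a middle diagram with lists indexed by $J^+$, with $a_j\ne b_j$ exactly for $j\in J$, and with no edge $a_ja_{j+1}$ or $b_jb_{j+1}$.

Let $M_{p,q}$, $\Lambda_{p,k}$, $Q_k$ and $W_J$ be the sums of $Z_D$ over $\mathcal D(p,q)$, $\mathcal L(p,k)$, $\mathcal M(k)$ and the $J$-blocks, respectively.

We regard $W_J$ as an operator on $L^2(\Omega^k)$. It is *$J$-local*: it acts on the coordinates in $J^+$, and commutes with multiplication by functions of the coordinates outside $J$. Operators that are local for disjoint nonadjacent intervals commute.

Let $H$ be multiplication by $\prod_{j<k}h(x_j,x_{j+1})$, and let $H_J$ be the part of this product with $j,j+1\in J^+$. Finally, let $\mathcal N\subset L^2(\Omega^k)$ be spanned by the functions which depend on some coordinate only through its class.

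**Proposition 3.1.**

(a) *The four series above converge absolutely for small $|z|$, and their sums extend holomorphically to a connected neighbourhood of $[0,1]$. This remains true if one prescribes equalities or adjacencies among the roots, or their absence.*

(b) *At $z=1$, one has $W_J=U_J+U_J'+U_J''$ with real $J$-local terms. The ranges of $U_J'$ and $(U_J'')^{\mathsf T}$ lie in $\mathcal N$. The operator $T_J=H_J^{1/2}U_JH_J^{1/2}$ is symmetric, and $\|T_J\|\le6^{-|J|}$.*

**Lemma 3.2.** *For small $|z|$, one has $M_{p,q}=\sum_{k\le\min(p,q)}\Lambda_{p,k}Q_k\Lambda_{q,k}^{\mathsf T}$.*

Let us finish the proof assuming these two statements. From now on in this subsection, all sums are evaluated at $z=1$. Each combinatorial identity below is first obtained for small $z$, with $1+g_z$ in place of $h$, and is then continued to $z=1$.

*The functional and its relations.* Take noncommuting self-adjoint indeterminates $X_u$, $u\in\Omega$, and write $X(\xi)=\sum_x\xi(x)X_{x_1}\cdots X_{x_p}$. Define a unital linear functional by
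$$\varphi(X(\xi))=\langle\xi,M_{p,0}1\rangle.$$
Sliding legs around the rectangle shows that $\varphi$ is tracial and that, for real $\xi,\eta$,
$$\varphi(X(\xi)X(\eta)^*)=\langle\xi,M_{p,q}\eta\rangle.\tag{4}$$
Listing the diagrams with two legs gives
$$\varphi(X_uX_v)=\delta_{uv}t(u)+t(u)t(v)h(u,v).\tag{5}$$

If $a_1\ne a_2$, the edge $a_1a_2$ can be inserted or deleted without affecting planarity or anchoring. In $\varphi(X_uX_uw)$, where $w$ is a word, the diagrams with $a_1\ne a_2$ therefore contribute a multiple of $h(u,u)=0$. Those with $a_1=a_2$ give $\varphi(X_uw)$. Thus
$$\varphi((X_u^2-X_u)w)=0.\tag{6}$$

Next, $\Lambda_{k,k}=I$, because a diagram in $\mathcal L(k,k)$ has $A=B$ and hence no other vertex. The family $\mathcal M(1)$ consists of a vertex and an edge, so $Q_1\mathbf 1_{\Omega_i}=(1-z)\mathbf 1_{\Omega_i}=0$. Apply Lemma 3.2 with $p=1$. Only the term $k=0$ survives against $\mathbf 1_{\Omega_i}$, and we obtain
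$$\varphi\Big(\Big(\sum_{u\in\Omega_i}X_u-L\Big)w\Big)=0.\tag{7}$$

This relation propagates to all degrees:
$$Q_k\mathcal N=0.\tag{8}$$
Indeed, let $\xi(x)=\mathbf 1_{\Omega_i}(x_j)\,\xi'((x_l)_{l\ne j})$. By (4), (7) and traciality, the block matrix $(M_{p,q})_{p,q\le k}$ annihilates $\zeta=(0,\dots,0,-L\xi',\xi)$. By Lemma 3.2, this matrix is $\Lambda\,\mathrm{diag}(Q_0,\dots,Q_k)\Lambda^{\mathsf T}$, where $\Lambda$ is lower triangular with identity diagonal. The last component of $\Lambda^{\mathsf T}\zeta$ is $\xi$, so $Q_k\xi=0$.

*Positivity.* By (4) and Lemma 3.2, it suffices to prove that $Q_k\ge0$.

In a middle diagram, a vertex $a_j=b_j$ and its two legs cut the rectangle horizontally. A resulting strip containing no index with $a_j\ne b_j$ has at most two roots, and hence no other vertex. Every other strip becomes a block once the edges between consecutive roots on the same side are removed. Conversely, blocks can be stacked and those edges inserted freely. Summing over these insertions gives
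$$Q_k=\sum_{\mathcal J}H\prod_{J\in\mathcal J}(W_JH_J)=\sum_{\mathcal J}\Big(\prod_{J\in\mathcal J}H_JW_J\Big)H,\tag{9}$$
where $\mathcal J$ runs over the families, possibly empty, of disjoint nonadjacent intervals.

Let $\xi$ be real. By (8), subtracting an element of $\mathcal N$ does not change $\langle\xi,Q_k\xi\rangle$. Projecting $H^{1/2}\xi$ orthogonally onto $H^{1/2}\mathcal N$, we may therefore assume that $H\xi\perp\mathcal N$.

Expand (9) using Proposition 3.1(b). A factor $U_J'$ can be moved next to $H$ in the first expression, and a factor $U_J''$ can be moved next to $H$ in the second. Hence every term containing either of them contributes zero, and
$$\langle\xi,Q_k\xi\rangle=\langle H^{1/2}\xi,P_kH^{1/2}\xi\rangle,\qquad P_j:=\sum_{\mathcal J\text{ in }\{1,\dots,j\}}\ \prod_{J\in\mathcal J}T_J.$$

We now use an operator version of Dobrushin's induction [9]. With $P_0=P_{-1}=I$,
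$$P_j=P_{j-1}+\sum_{l=1}^jP_{j-l-1}T_{\{j-l+1,\dots,j\}},$$
and the two factors in each summand commute. Suppose that $P_i\ge P_{i-1}/2>0$ for $0\le i<j$. Then the $l$th summand is at least $-6^{-l}P_{j-l-1}\ge-3^{-l}P_{j-1}$. Thus $P_j\ge P_{j-1}/2$. By induction $P_k>0$, and $\varphi$ is positive.

*Conclusion.* By (6), the $X_u$ act as orthogonal projections in the GNS representation of $\varphi$. They generate a tracial von Neumann algebra. By (7), the operators $X_u/L$, $u\in\Omega_i$, form a measurement. By (5), these measurements have the required correlations. ∎

### 3.2. Cutting a diagram

*Proof of Lemma 3.2.* We construct a bijection
$$\mathcal D(p,q)\longleftrightarrow\bigsqcup_k\mathcal L(p,k)\times\mathcal M(k)\times\mathcal L(q,k).$$
From right to left, it reflects the third piece and glues the three pieces along their lists of $k$ roots. By (3), such a gluing composes the operators, so the lemma will follow.

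*Cutting.* Let $D\in\mathcal D(p,q)$, and let $k$ be the minimum size of a separator. Write $N(X)$ for the set of neighbours of $X$. For $X\subset V\setminus B$, the set $\partial X=(A\cup N(X))\setminus X$ is a separator. Conversely, any separator $T$ contains $\partial X_T$, where $X_T$ is the set reachable from $A\setminus T$ in $D-T$.

The function $|\partial X|=|A\cup X\cup N(X)|-|X|$ is submodular, so it has a least minimizer $X$. Put $S=\partial X$. Then $|S|=k$, $X=X_S$, and $X\subset X_T$ for every minimum separator $T$. Define $X',S'$ in the same way from the right. Since $X\subset X_{S'}$, the set $X$ misses $X'\cup S'$. Likewise $X'$ misses $X\cup S$.

The left piece consists of $X\cup S$ and the edges meeting $X$. The right piece is defined symmetrically. The middle piece is induced on $V\setminus(X\cup X')$.

By Menger's theorem there are $k$ disjoint paths from $A$ to $B$. Each stays in $X$ until its unique vertex in $S$, crosses the middle piece to its unique vertex in $S'$, and then stays in $X'$. Prolonged by legs, they form disjoint arcs across the rectangle, which order $S$ and $S'$ from top to bottom. This order is determined by the left legs used, and equally by the right legs used. The initial segments of one family of paths can be joined, at $S$ or at $S'$, to the final segments of any other. Hence the order depends neither on the paths nor on the drawing.

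The discarded portions of the arcs serve as legs, so the pieces are planar. Their nonroots keep all their neighbours, so they are anchored. A separator of the left piece is a separator of $D$. If it has at most $k$ vertices, it misses $X$ and therefore equals $S$. The three pieces thus belong to the stated families.

*Gluing.* Conversely, glue three such pieces along $S$ and $S'$, and let $X$ be the vertex set of the left piece with $S$ removed. The result is simple and planar, and concatenation gives $k$ disjoint paths from $A$ to $B$. Thus $X$ minimizes $|\partial X|$. If $X_0\subset X$ is the least minimizer, then $\partial X_0$ is a separator of size $k$ of the left piece. So $\partial X_0=S$ and $X_0=X_S=X$. The same holds on the right, and cutting recovers the pieces.

It remains to check anchoring. Suppose that a nonempty set $Y$ of nonroots has at most two outside neighbours. We may take $Y$ connected. Since the pieces are anchored, $Y$ meets $S\cup S'$, say at $s\in S$. The path through $s$ starts and ends outside $Y$. It therefore contains an outside neighbour $w$ of $Y$ before $s$, and another one $w'$ after $s$. These are the only two, so no other path meets $Y$, and $Y\cap S=\{s\}$. Since $w\in X$ and $w'\notin X$,
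$$\partial\big(X\setminus(Y\cup\{w\})\big)\subset(S\setminus\{s\})\cup\{w\}.$$
This contradicts the minimality of $X$. ∎

### 3.3. Summation of the diagrams

We first record two facts about counting.

Diagrams have no nontrivial automorphisms. This is clear when there are at most two roots. Otherwise, keep one leg at each root, join the roots in a cycle, and join them all to a new outer vertex. The resulting simple graph is planar, and it is 3-connected by anchoring. An automorphism fixes the new vertex and all its neighbours. By Whitney's theorem on the uniqueness of the embedding, it is the identity.

Next, expand each factor $g_z$ in (3) into its two terms. This colours each edge either *weak*, for $\gamma$, or *flat*, for the other term. Adding the legs and the boundary of the rectangle turns a nonempty diagram with $v$ vertices and $r$ legs into a connected plane map with at most $3v+2r$ edges. There are at most $12^e$ rooted planar maps with $e$ edges [16]. So, for an absolute constant $C_0$, there are at most $C_0^{v+p+q}$ coloured $(p,q)$-diagrams with $v$ vertices.

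**Definition 3.3.** Consider the nonroots having exactly two flat edges and two weak edges. A *chain* is a maximal flat path $y_1,\dots,y_r$ of such vertices, all having the same two weak neighbours $w,w'$. Its *length* is $r$. A coloured diagram is *reduced* if all its chains have length at most three.

By anchoring, a chain cannot close into a flat cycle. Chains are responsible for the possible divergence, and the next lemma will let us sum them exactly.

**Lemma 3.4.** *Changing the length of a chain from one value $r\ge3$ to another preserves each family in Proposition 3.1(a).*

*Proof.* Shortening is an edge contraction, followed by the removal of duplicate edges. For lengthening, note that $y_2$ is the centre of a wheel with rim $y_1,w,y_3,w'$. Flat and weak edges therefore alternate around $y_2$, and it can be split into two vertices. Thus planarity is preserved.

Let $I=\{y_2,\dots,y_{r-1}\}$. Consider a family of paths with ends outside $I$, disjoint except possibly for one common endpoint. Each passage through $I$ joins two vertices of the cycle $y_1,w,y_r,w'$. If these are adjacent on the cycle, replace the passage by their edge. At most one passage remains, because a passage from $y_1$ to $y_r$ uses all of $I$. That passage can be made for any $r\ge3$.

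By Menger's theorem, our connectivity conditions assert the existence of such families. This is immediate for middle diagrams. Uniqueness of the separator $B$ in a left diagram means that there are $k$ disjoint paths from $A$ to $B$ and, for each $b\in B\setminus A$, there are $k+1$ such paths which are disjoint except that two end at $b$. Anchoring means that each nonroot has three paths to the roots, disjoint except at their origin. This last property is preserved for vertices outside $I$, so a set violating anchoring would lie in $I$. But every nonempty subset of $I$ has at least four outside neighbours.

The remaining conditions are clearly unaffected. ∎

If a nonroot meets exactly one weak edge, summing over its label gives zero, because $\gamma$ has mean zero on classes. We discard all such coloured diagrams.

**Lemma 3.5.** *Let $D$ be a nonempty reduced diagram that has not been discarded. Let $K\subset V$ contain the roots and an endpoint of every weak edge. Let $F$ consist of a spanning tree in each component of $D-K$, and let $f$ be the number of flat edges of $D$ outside $F$. Then $F$ has at most $2|K|$ components, and*
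$$|V|\le250(|K|+f).$$

*Proof.* In a simple planar bipartite graph, a side whose degrees are all at least three has at most twice as many vertices as the other side. Contracting the components of $D-K$ and using anchoring gives the first claim. The same fact shows that at most $2|K|$ vertices outside $K$ meet three or more weak edges.

Fix a drawing. Mark these vertices, the vertices of $K$, the endpoints of the $f$ edges, and one point outside the rectangle. The number $s$ of marked points is at most $4(|K|+f)$. An unmarked vertex has all its flat edges in $F$, and has zero or two weak edges. Call it *thin* if its degree in $F$ is at most two. Since nonroots have degree at least three, thin vertices have two weak edges. A forest has at least as many leaves as vertices of degree three or more. So, if there are $\theta$ thin vertices, then $|V|\le2s+2\theta$.

Regard each thin vertex, with its two weak edges, as one edge of a plane multigraph on the marked points. Call two parallel edges *consecutive* if the disc they enclose contains no marked point and no further edge of the multigraph. Such a disc contains no vertex of $D$ in its interior. Indeed, interior vertices would be unmarked and not thin. A component of $F$ restricted to them would then have at least three outside neighbours in $F$, whereas only the two thin vertices on the boundary are available.

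Group the edges of the multigraph into maximal runs of consecutive edges. After keeping one edge from each run, every pair of parallel edges has marked points on both sides. Euler's formula then bounds the number of runs by $3s$ (see [1]).

Let $y_1,\dots,y_r$ be the thin vertices of a run, with weak neighbours $w,w'$. For $1<j<r$, the only possible flat neighbours of $y_j$ are $y_{j\pm1}$. At most one of the edges $y_jy_{j+1}$ is missing, since the vertices between two missing edges would have only $w,w'$ as outside neighbours. Six successive vertices joined by flat edges would yield a chain of length at least four. Hence $r\le10$. It follows that $\theta\le30s$ and $|V|\le62s$. ∎

*Proof of Proposition 3.1.* Let $\mathcal O$ be the set of complex numbers at distance less than $1/(2\beta^3)$ from $[0,1]$. By (2), $|1+z\chi_i|\ge1/(2\beta)$ on $\mathcal O$.

*Summing the chains.* In a nonzero term of (3), all labels on a chain lie in one class $\Omega_i$. Adding a vertex to the chain and summing over its label multiplies the term by $-z\chi_i(\sigma w,\sigma w')$. For a reduced diagram $D$, define $\widehat Z_D$ by inserting into (3) the factor
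$$\big(1+z\chi_i(\sigma w,\sigma w')\big)^{-1}\tag{10}$$
for each chain of length three. This operator is holomorphic on $\mathcal O$. For small $z$, it is the sum of the operators of all coloured diagrams obtained by lengthening these chains. By Lemma 3.4 and the absence of automorphisms, each coloured member of one of our families arises exactly once in this way from a reduced member.

*A bound for one diagram.* We consider two situations.

- For part (a), $D$ is any nonempty reduced diagram, $Y$ is its set of roots, and $\xi,\eta$ are indicators of points.
- For part (b), $D$ is a reduced block, $Y=A\cap B$, and $\xi,\eta$ are unit vectors.

In a block, no edge joins two vertices of $A$ or two vertices of $B$. For consecutive roots this is the definition, and any other such edge would cross one of the horizontal arcs.

Choose a maximum matching among the weak edges avoiding $Y$, and let $\nu$ be its size. Let $K$ consist of the matched vertices and all roots. Then Lemma 3.5 applies; let $F$ and $f$ be as there. We claim that, on $\mathcal O$,
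$$|\langle\xi,\widehat Z_D\eta\rangle|\le\beta^{5|V|}(mL)^{3|K|}L^{-f}\lambda^{\nu/4}.\tag{11}$$

First fix the classes of all labels. They must be constant on the components of $F$, so there are at most $m^{3|K|}$ choices. The remaining sum is $L^{|V|}$ times an expectation over independent labels with laws $\mu_i$. There are at least $|V|-3|K|+f$ flat edges, each contributing $-z/L$. The total power of $L$ is thus at most $L^{3|K|-f}$.

Keep the weak edges, and add an edge $ww'$ for each factor (10). This graph is planar, since the new edge can be drawn alongside $w,y_2,w'$. None of the pairs $ww'$ belongs to the matching, because it could otherwise be replaced by $wy_1$ and $w'y_2$. Contract the matching and apply the four colour theorem. We obtain at least $\nu/4$ matched edges, no two of which are joined by an edge of this graph. Orient them so that no tail is in $B$ and no head is in $A$.

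Now condition on the labels of all vertices outside the chosen edges. Apart from the factors $\gamma$ on these edges, the integrand is a function of the tails times a function of the heads. The tensor product of the chosen kernels has norm at most $\lambda^{\nu/4}$. There are at most $3|V|$ edges and at most $|V|$ factors (10), and $|z|\le\beta$. Applying the Cauchy–Schwarz inequality to the remaining expectation, and leaving out the powers of $L$, we obtain the bound
$$\beta^{3|V|}(2\beta)^{|V|}\lambda^{\nu/4}\big(\mathbb E|\xi(\sigma a)|^2\big)^{1/2}\big(\mathbb E|\eta(\sigma b)|^2\big)^{1/2}.$$
In both situations the last two factors are at most one. This proves (11).

By Lemma 3.5 and the definition of $L$, we have $(12C_0^3\beta^6)^{|V|}\le L^{|K|+f}$. Together with (1), this turns (11) into
$$|\langle\xi,\widehat Z_D\eta\rangle|\le(12C_0^3\beta)^{-|V|}(mL^2)^{3|K|-30\nu}.\tag{12}$$

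*Proof of (a).* For a diagram with $r$ legs, $|K|\le2\nu+r$. So the last factor in (12) is at most $(mL^2)^{3r}$. By the count of diagrams, $\sum\widehat Z_D$ converges absolutely and uniformly on $\mathcal O$.

If $|z|<1/(2\beta^3)$, then $|z\chi_i|\le1/2$. The same estimate applies to each term in the geometric expansions of (10), with an additional factor $1/2$ for each added vertex. Summing over the lengths costs at most $2^{|V|}$, which (12) absorbs. Hence the original series converges absolutely, and its sum is $\sum\widehat Z_D$.

*Proof of (b).* Write $W_J=\sum\widehat Z_D$ at $z=1$. Let $U_J'$ collect the reduced blocks in which some $a_j$, $j\in J$, meets no weak edge. Such a block depends on the label of $a_j$ only through its class, so the range of its operator lies in $\mathcal N$. Let $U_J''$ collect the remaining blocks in which some $b_j$, $j\in J$, meets no weak edge. The same argument applies to its transpose. The other blocks form $U_J$, which is symmetric by reflection.

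In a block contributing to $U_J$, choose a weak edge at each $a_j$, $j\in J$. It avoids $Y$, and it cannot cross the horizontal arcs with indices $j\pm1$. The edges chosen at indices differing by at least three are therefore disjoint. Thus $\nu\ge\lceil|J|/3\rceil$, and
$$|K|\le2\nu+2|J|+2\le10\nu.$$
The last factor in (12) is then at most one.

A block with $v$ vertices has at most $2v$ legs, so there are at most $C_0^{3v}$ of them. Moreover $v\ge2|J|$ and $\|H_J\|\le\beta^{|J|+1}\le\beta^v$. We conclude that
$$\|T_J\|\le\sum_{v\ge2|J|}12^{-v}\le6^{-|J|}.\qquad∎$$
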